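\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Pm}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1. #2.}\ }
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\title{The sharp affine Fourier restriction theorem\\ for convex hypersurfaces and their cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Fourier restriction to the boundary of an arbitrary convex body in $\R^n$, equipped with affine surface measure. We prove the estimate in the full conjectured range, on the scaling line, with a constant independent of the body. The corresponding estimate for conical surfaces follows. The main tool is a reverse square function inequality for frequency sets in convex position.
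\end{abstract}

\tableofcontents

\section{Introduction and first considerations}

\subsection{Introduction}
Let $K\subset\R^n$ be a convex body and $\sigma$ the surface measure of $\partial K$. By Alexandrov's theorem the Gaussian curvature $\kappa$ exists almost everywhere, and $\dd\mu=\kappa^{1/(n+1)}\dd\sigma$ is the \emph{affine surface measure}. An \emph{affine restriction estimate} is an inequality
\begin{equation}\label{main}
\|\hat f\|_{L^q(\partial K,\mu)}\le C\|f\|_{L^p(\R^n)},\qquad f\in\mathcal S(\R^n).
\end{equation}
The affine restriction conjecture for convex hypersurfaces (see Carbery and Ziesler [CZ]) predicts that the weight compensates for every degeneracy: each scale invariant estimate conjectured for the ball should hold for all $K$ with one constant.

For $n=2$ this is a theorem of Sj\"olin [Sj], extended to non-smooth curves by Fraccaroli [F]. For $n\ge3$ there are results for surfaces of revolution [CKZ], results under multiplicity hypotheses [O], and $L^2$-based estimates off the scaling line for smooth surfaces in $\R^3$ [L]. The sphere itself was settled only in recent manuscripts: by OpenAI [OA1, OA2] off the scaling line, and by Chung [Ch] on it. Temur [Te] deduced from [OA2] the reverse square function estimate for elliptic quadrics.

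For cones, Buschenhenke [Bu] found the sharp range in $\R^3$ when the cross-section has finite type, by means of a weight related to affine arclength. Hickman [H] derived weighted estimates for cones from Sj\"olin's theorem by slicing; see also [N].

We prove the conjecture for all convex bodies in every dimension. No result of [OA1, OA2, Ch, Te] is used, but we take one essential idea from [OA2], as it is described in [Te]: to solve a quaternionic Monge--Amp\`ere equation in auxiliary variables. There it is combined with a conservation law for the wave equation. Here it only produces weights, and the passage from weights to waves is combinatorial and uses nothing but convexity.

\subsection{The main theorem and necessary conditions}
Throughout we write
\[
d=n-1,\qquad \alpha=\frac{n-1}{n+1},\qquad p_*=\frac{2n}{n-1}=1+\frac1\alpha .
\]

\begin{thm}\label{T1}
Let $n\ge2$, $1\le p<\frac{2n}{n+1}$ and $q=\alpha p'$. Then \eqref{main} holds for every convex body $K\subset\R^n$, with a constant depending only on $n$ and $p$.
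\end{thm}

Both conditions are necessary. Dilating $K$ shows that a uniform constant forces $q=\alpha p'$, and the ball forces $p<\frac{2n}{n+1}$.

\begin{cor}\label{cone}
Let $p,q$ be as above and $\Gamma=\{(z\xi,z):\xi\in\partial K,\ 1\le z\le2\}$. Then
\[
\|\hat f\|_{L^q(\Gamma,\dd\mu\dd z)}\le C_{n,p}\|f\|_{L^p(\R^{n+1})}.
\]
If $\sigma\{\kappa\le s\}\le Cs^b$ for all $s>0$, with $b>0$, then restriction also maps $L^p(\R^{n+1})$ to $L^{t,\infty}(\Gamma,\dd\sigma\dd z)$, where $\frac1t=\frac1q\big(1+\frac1{b(n+1)}\big)$.
\end{cor}

For the first claim, apply Theorem \ref{T1} for each $z$ to the partial Fourier transform of $f$ in the last variable. Then use $q\le p'$ and the inequalities of Minkowski and Hausdorff--Young. The second claim follows by optimising $\sigma(E)\le Cs^b+s^{-1/(n+1)}\mu(E)$ in $s$. For a curve of type $M$ we have $b=1/(M-2)$, which gives the critical line $1/t=(M+1)/p'$ of [Bu].

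\begin{defi}
Finitely many sets $\theta_j=z_j+T_j$, with $T_j=-T_j$ convex bodies, are \emph{in convex position} if each double $z_j+2T_j$ is disjoint from the convex hull of the other doubles.
\end{defi}

\begin{thm}\label{T2}
Let the $\theta_j$ be in convex position, with $B(0,\delta)\subset T_j$ and with doubles contained in $B(0,1)$. If $f_j\in\mathcal S(\R^n)$ and $\operatorname{supp}\hat f_j\subset\theta_j$, then
\[
\Big\|\sum_jf_j\Big\|_{p_*}\le C_{n,\e}\,\delta^{-\e}\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{p_*}.
\]
\end{thm}

Theorem \ref{T2} is proved in Chapter \ref{ch3}. The argument follows the broad--narrow scheme of Bourgain and Guth [BG], with many broad directions as in [G2] and an iteration over blocks of scales as in [G1].

To reach the scaling line we must remove the loss $\delta^{-\e}$, although a convex surface may have structure at arbitrarily many unrelated scales. Chapter \ref{ch4} does this for exponential sums; a scale-free estimate for points on convex curves is proved in [CDW]. Chapter \ref{ch5} shows that near-extremisers concentrate in one convex set. These chapters borrow Tao's sparse decompositions [T] and the separation of high and low frequencies from [GSW].

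\section{Reduction of the problem}

\subsection{Preparations}
Implicit constants may depend on $n$ and on small parameters such as $\e$, but never on $K$. A constant $C$ in an exponent depends only on $n$ unless stated otherwise. We write $\E g=\widehat{g\mu}$, and the \emph{spectrum} of a function is the support of its Fourier transform, with reflections ignored.

We may assume that $\partial K$ is smooth and $\kappa>0$. Indeed, mollify the gauge of $K$ at scale $s$, add $s|\xi|^2$, and take the unit sublevel set. Pull the affine measures back to the sphere by radial projection. Their densities are bounded in $L^{n+1}$, and as $s\to0$ they converge wherever the gauge has a second order expansion. Hence they converge in $L^1$, and \eqref{main} passes to the limit.

Let $\n$ be the Gauss map and $\nu(E)=\int_E\kappa\dd\sigma=|\n(E)|$. H\"older's inequality gives
\begin{equation}\label{hold}
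\mu(E)\le\sigma(E)^{\frac n{n+1}}\nu(E)^{\frac1{n+1}},\qquad
\int_E\kappa^{\frac2{n+1}}\dd\sigma\le\mu(E)^{\frac dn}\nu(E)^{\frac1n}.
\end{equation}
By convexity $\sigma(B(\xi,r))\lesssim r^d$, and the mean curvature has integral $O(1)$ over a unit ball. A linear map multiplies $\mu$ by $|\det|^\alpha$. Consequently $\mu(P)\lesssim|P|^\alpha$ for every convex set $P$.

\begin{lem}\label{sparse}
Let $E\subset\partial K$ have diameter $O(1)$, let $r\ge1$ and $0<\eta<\frac12$. Let $x_1,\dots,x_J$ be $(Jr/\eta)^C$-separated, and suppose that the normals of $E$ make an angle at least $\eta$ with all vectors $x_i-x_{i'}$, $i\ne i'$. Then for $f$ supported in $E$,
\[
\sum_i\int_{B(x_i,r)}|\widehat{f\sigma}|^2\lesssim r\int|f|^2\dd\sigma,\qquad
\sum_i\sup_{B(x_i,1)}|\widehat{f\sigma}|^2\lesssim\int|f|^2\dd\sigma .
\]
\end{lem}
\begin{proof}
Let $a\ge\one_E$ be a unit bump function in $\xi$, multiplied by smooth cutoffs in $\n(\xi)$ which vanish within angle $\eta/2$ of the vectors $x_i-x_{i'}$. Consider the kernel $\widehat{a\sigma}(x-y)$ on the union of the balls. Its diagonal blocks have norm $O(r)$, by Plancherel's theorem and $\sigma(B(\xi,1/r))\lesssim r^{-d}$. In the other blocks, integrate by parts once along the tangential part of $x-y$. Derivatives of $\n$ are bounded by the mean curvature, so the kernel is $O(J^2\eta^{-2}|x-y|^{-1})$. The first inequality follows by $TT^*$, and the second from it by Sobolev embedding.
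\end{proof}

By \eqref{hold}, the angle condition can be arranged by removing from $E$ a set of $\mu$-measure
\begin{equation}\label{remove}
\lesssim\sigma(E)^{\frac n{n+1}}(J^2\eta^d)^{\frac1{n+1}}.
\end{equation}

\subsection{The two central estimates}
In both propositions below, each of $E\subset\partial K$ and $U\subset\R^n$ is covered by $R$ unit balls, \emph{in arbitrary position}. Moreover $m=\mu(E)\ge1/R$ and $|g|\le\one_E$.

\begin{prop}\label{PA}
We have $\int_U|\E g|^{p_*}\lesssim R^\e m$ for every $\e>0$.
\end{prop}

\begin{prop}\label{PB}
Let $n\ge3$. For every $\e>0$ there is $\eta>0$ with the following property for large $R$. If $|\E g|\ge R^{-\eta}m$ on $U$ and $|U|\ge R^{-\eta}m^{-1/\alpha}$, then there is a convex set $P$ with $|P|\le R^\e/|U|$ and $\mu(E\cap P)\ge R^{-\e}m$.
\end{prop}

Their proofs occupy the remaining chapters. We first deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{T1}]
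By [Sj] we may take $n\ge3$. Let $E\subset\partial K$ be arbitrary, $m=\mu(E)$, $|g|\le\one_E$ and $\lambda\ge1$. Suppose $|\E g|\ge m/\lambda$ on a set $U$ of finite positive measure. We claim that
\begin{equation}\label{rwt}
|U|\lesssim\lambda^{p_*+\e}m^{-1/\alpha}.
\end{equation}
This says that $\E$ has restricted weak type $(q',p')$ for all $p'>p_*$ and $q=\alpha p'$. Since $q'<p'$, Marcinkiewicz interpolation and duality then give the theorem. By dilation we may take $|U|=1$, and we may then assume $m\ge1$.

\step1{Decomposition by density}
Convex sets of volume $1$ have $\mu$-measure at most some $C_0$. For $k=1,2,\dots$, remove from $E$, for as long as possible, convex sets of volume $1$ which carry remaining mass at least $C_02^{-k}$. Let $E_k$ be the part removed at stage $k$. These sets exhaust $E$ up to a null set, and
\begin{equation}\label{dens}
\mu(E_k\cap P)\lesssim2^{-k}(1+|P|)\qquad\text{for convex }P.
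\end{equation}
Put $\lambda_k=2k^2\lambda$. The sets $U_k=\{x\in U:|\E(g\one_{E_k})(x)|\ge m/\lambda_k\}$ cover $U$.

\step2{Shapes}
Fix $k$ and let $R=(2^k\lambda m)^{C}$. The set $E_k$ is a disjoint union of $O(2^km)$ sets $E^j$, each lying in an ellipsoid of volume $\approx1$. Let $T_j$ be the dual ellipsoid, normalised to volume $1$. Call $j$ \emph{significant} at $x$ if $|\E(g\one_{E^j})(x)|\ge t:=c2^{-k}/\lambda_k$. The other indices contribute at most $m/(2\lambda_k)$ in total.

The set where $j$ is significant is covered by $R$ translates of $RT_j$. Otherwise, in coordinates where $T_j$ is a ball, it would contain $J=Ct^{-2}$ points which are $R$-separated. After removing mass $t/2$ according to \eqref{remove}, Lemma \ref{sparse} and \eqref{hold} would give $Jt^2\lesssim1$, which is false for large $C$.

Let the distance of $j$ and $j'$ be the logarithm of the least $\Lambda$ with $T_j\subset\Lambda T_{j'}$ and $T_{j'}\subset\Lambda T_j$. If it exceeds $\rho=C\log R$, then translates of $RT_j$ and $RT_{j'}$ meet in measure at most $R^{-10}$. So after deleting a set of measure $1/(8k^2)$ from $U_k$, the significant indices at each point $x$ lie within distance $\rho$ of one index $j(x)$. They carry mass at least $m/(2\lambda_k)\ge m/R$.

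\step3{A bound for every $k$}
For each $x$ there is $l\le1/\e$ such that the mass of the ball of radius $5^{l+1}\rho$ about $j(x)$ is at most $R^\e$ times that of the ball of radius $5^l\rho$. For each $l$ choose a maximal disjoint family of the smaller balls. The corresponding larger balls have masses $m_s$ with $\sum m_s\lesssim R^\e m$. For each $x$, one of them contains all significant indices.

After a volume preserving linear map, Proposition \ref{PA} applies to each larger ball, with $R$ replaced by a power $R^{C(\e)}$. Summing over the balls gives
\begin{equation}\label{Uk}
|U_k|\le\frac1{8k^2}+C_\e R^{2\e}\lambda_k^{p_*}m^{-1/\alpha}.
\end{equation}

\step4{Large $k$}
We claim that $|U_k|\le1/(4k^2)$ if $2^k\ge(2\lambda m)^B$, where $B=B(n)$ is large. Suppose not. At most $2\lambda_k$ of the $\rho$-balls about the indices $j(x)$ can be disjoint. Hence one ball of radius $3\rho$ contains all significant indices on a subset of $U_k$ of measure at least $1/(16k^2\lambda_k)$.

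After a volume preserving map, Proposition \ref{PB} applies to this ball and this subset, with parameter $2^{Ck}$, provided $B$ is large in terms of $\eta$. We obtain $P$ with $|P|\le2^{C\e k}$ and $\mu(E_k\cap P)\ge2^{-C\e k}$. For a small fixed $\e$ this contradicts \eqref{dens}.

Summing \eqref{Uk} over the remaining $k$ yields $1\lesssim(\lambda m)^{C\e}\lambda^{p_*}m^{-1/\alpha}$. This implies \eqref{rwt}.
\end{proof}

\section{Estimation of the square function}\label{ch3}

\subsection{Weights}
For $N\in\mathbb N$, an \emph{$N$-set} is a nonempty union of non-overlapping intervals of length $1/N$ in $[-1,1]$. For $V\ge0$ and $R\ge3$ define
\[
\Pm_RV(x)=\sup\ \frac{\min_j|A_j|}{1+(N+\max_j|v_j|)/R}\cdot\frac1{\prod_j|A_j|}\int_{A_1\times\dots\times A_n}V\Big(x+\sum_jt_jv_j\Big)\dd t .
\]
The supremum runs over all $N$, all $N$-sets $A_j$ and all vectors $v_j\in\R^n$. Let $\W(R,B)$ be the class of positive continuous $w$ with $\Pm_Rw\le B(\log R)^Bw$. The class is preserved by restriction to hyperplanes. Composition with a linear map of norm at most $\Lambda$, $\Lambda\ge1$, replaces $\Pm_R$ by $\Pm_{R/\Lambda}$.

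Call $V$ \emph{tempered} if $V(x)\le(1+|x-y|)^{n+1}V(y)$ for all $x,y$. Lemma \ref{max} in the Appendix gives $\|\Pm_RV\|_n\le A\|V\|_n$ for tempered $V$, with $A=C(\log R)^C$. Rubio de Francia's series $w=\sum_{k\ge0}(2A)^{-k}\Pm_R^kV$ therefore satisfies
\begin{equation}\label{rdf}
w\ge V,\qquad w\text{ is tempered},\qquad w\in\W(R,C),\qquad\|w\|_n\le2\|V\|_n .
\end{equation}

\begin{thm}\label{TW}
In the setting of Theorem \ref{T2}, every $w\in\W(\delta^{-3},B)$ satisfies
\[
\int w\Big|\sum_jf_j\Big|^2\le C_{n,B,\e}\,\delta^{-\e}\sum_j\int w|f_j|^2 .
\]
\end{thm}

Theorem \ref{T2} follows by duality, since $(p_*/2)'=n$. Indeed, $|\sum f_j|^2$ has bounded spectrum, so a test function $V\in L^n$ may be replaced by the tempered function $V*(1+|\cdot|)^{-n-1}$, and then by $w$.

For a symmetric convex body $T$ let $\phi_T=|T|^{-1}(1+\|\cdot\|_T)^{-D}$, and write $\phi_r$ if $T=B(0,r)$. The exponent $D$ is large and may drop by a bounded amount in each of boundedly many steps. We use three standard facts.
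\begin{itemize}
\item[(a)] If the spectrum of $f$ lies in a translate of the polar $T^\circ$, then $|f|^2\lesssim|f|^2*\phi_T$.
\item[(b)] If the $f_Q$ have spectra in boundedly overlapping cubes of side $\approx1/r$, then $|\sum f_Q|^2*\phi_r\lesssim\sum|f_Q|^2*\phi_r$.
\item[(c)] If $\psi_Q$ are bump functions adapted to such cubes, then $\sum|\psi_Q(D)f|^2\lesssim|f|^2*\phi_r$.
\end{itemize}
Taking all $A_j=[-1,1]$ shows that, for $w\in\W(R,B)$ and $\operatorname{diam}T\lesssim R$,
\begin{equation}\label{A1}
w*\phi_T(x)\lesssim(\log R)^Bw(y)\qquad\text{if }x-y\in CT.
\end{equation}

\subsection{Transversal interactions}
The operator $\Pm_R$ only sees product sets. The next lemma shows that this suffices for all sets which are rich in $n$ directions.

\begin{lem}\label{rich}
Let $w\in\W(R,B)$ with $M\le R\le M^B$. Let $\emptyset\ne Z\subset\{0,\dots,M-1\}^n$, and suppose that every axis-parallel line meeting $Z$ contains at least $\lambda M$ points of $Z$. If $w\ge1$ on $Z+[0,1]^n$, then $w\gtrsim M^{-\e}\lambda$ on $[0,M]^n$.
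\end{lem}
\begin{proof}
We may assume $\lambda\ge1/M$ and $1/\e\in\mathbb N$. Put $S=\e^{-2}$ and $L=\e^{-4}$. After enlarging $M$ by a bounded factor, $M=M_1^{L^2}$. Write all coordinates in base $M_1$. A \emph{box} is obtained by prescribing a number of leading digits of each coordinate. In this proof $\approx$ allows powers of $\log M$.

By Lemma \ref{unif} there is $Z'\subset Z$ with $|Z'|\approx|Z|$ such that occupied boxes of the same shape contain $\approx$ equally many points of $Z'$. Let $X$ be uniform on $Z'$. Up to $O(\log\log M)$, the entropy of the box containing $X$ is the logarithm of the number of occupied boxes of that shape.

\step1{Cutting the digits into words}
The set $Z'$ meets at most $|Z|/(\lambda M)$ lines in direction $j$. Hence $H(X_j\,|\,X_i,\,i\ne j)\ge\log(\lambda M)-O(\log\log M)$. Define the \emph{deficit} of a digit of $X_j$ as $\log M_1$ minus its entropy given the preceding digits and all other coordinates. The deficits are nonnegative, and their sum is at most $\log(1/\lambda)+O(\log\log M)$.

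Cut $X_j$ into consecutive words $X_j^1,\dots,X_j^L$ so that the sums of $(\text{deficit}+\e\log M_1)$ over the words are as equal as possible. Then each word has total deficit at most $(\log(1/\lambda)+4\e\log M)/L$, and it takes at most $M^{5/(\e L)}$ values.

\step2{Shifting}
Let $s\in\{0,\dots,S-1\}^n$. At stage $k=1,\dots,L-S$ reveal the words $Y_j=X_j^{k+s_j}$, and let $\mathcal F$ consist of all earlier words. Put
\[
I_k=\sum_jH(Y_j|\mathcal F)-H(Y_1,\dots,Y_n|\mathcal F)=\sum_jI(Y_j;Y_1,\dots,Y_{j-1}|\mathcal F).
\]
By the chain rule, the sum of the $j$-th mutual information over $s_j$ is at most $H(Y_1,\dots,Y_{j-1})\le5n\log M/(\e L)$. So for some $s$ we have $\sum_kI_k\le5n^2\e\log M$.

\step3{Propagating the lower bound}
Let $Q$ be an occupied box before stage $k$. Its occupied sub-boxes after stage $k$ fill a proportion $\approx e^{-I_k}$ of the product of their projections $A_j$. By Step 1, each $A_j$ fills at least a proportion $\lambda^{1/L}M^{-5\e/L}$ of its edge. The bound on $\Pm_Rw$ gives
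\[
\inf_Qw\gtrsim\lambda^{1/L}M^{-6\e/L}e^{-I_k}\min_{Q'}\inf_{Q'}w ,
\]
where $Q'$ runs over these sub-boxes. Multiply over $k$. In each coordinate at most $S$ words are unused at either end, and by \eqref{A1} they cost $M^{C\e}$. Thus $w\gtrsim M^{-C\e}\lambda$.
\end{proof}

Fix a small $\e$ with $\ell=1/\e\in\mathbb N$, and let $\delta$ be small. Choose dyadic numbers
\[
M\approx\delta^{-\e^2},\qquad h\approx\delta^{\e^3},\qquad r_k=M^k/h .
\]
An \emph{$r$-cell} is a cube of the standard grid of side $r$, and $w_r$ is obtained by averaging $w$ over $r$-cells. Let $L\approx\e^{-2}$ be the first index with $r_L\ge C/\delta$. For the moment we only assume $w\in\W(c\delta^{-2},B)$ and $B(0,c\delta)\subset T_j$. Convex position provides unit vectors $\n_j$ with
\begin{equation}\label{sep}
\n_j\cdot(\xi-\xi')>0\qquad\text{for }\xi\in z_j+2T_j,\quad\xi'\in z_i+2T_i,\quad i\ne j.
\end{equation}

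\begin{lem}\label{broad}
Let $e_1,\dots,e_\ell$ be unit vectors, any $n$ of which have determinant at least $h^n$ in modulus. Let $g_i$ be a sum of some of the $f_j$ with $|\n_j-e_i|\le1/M$. Then, summing over $r_0$-cells $Q$ with centres $c_Q$,
\[
\sum_Q\Big(\int_Qw\Big)\min_i\ \big(|g_i|^2*\phi_{r_0}\big)(c_Q)\lesssim\delta^{-C\e}\sum_j\int w|f_j|^2 .
\]
\end{lem}
\begin{proof}
\step1{One block of scales}
Fix $k<L$, an $r_{k+1}$-cell $Q$ and $n$ of the directions. We claim that the $r_k$-cells in $Q$ can be divided into classes $G_i$, one for each of these directions, such that
\begin{equation}\label{tube}
\frac1{|T|}\int_Tw_{r_k}\one_{G_i}\lesssim M^\e h^{-C}\,w_{r_{k+1}}|_Q
\end{equation}
for every tube $T$ of radius $r_k$, length $r_{k+1}$ and direction $e_i$.

Use the skew lattice spanned by the vectors $r_ke_i$. The cell $Q$ lies in a lattice box with $M'=Ch^{-n}M$ cells per side, and $T$ meets $O(h^{-C})$ lattice rows. By \eqref{A1}, up to logarithms, the value of $w_{r_k}$ on a cell is bounded by the infimum of $w$ on the skew cell containing its centre. Sort these skew cells by the dyadic size $t$ of that infimum. Values $t\le w_{r_{k+1}}|_Q$ are harmless, and $O(\log M)$ others occur.

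For each such $t$ put $\lambda=M^{\e/2}w_{r_{k+1}}|_Q/t$. Repeatedly remove a row containing fewer than $\lambda M'$ remaining cells, and assign those cells to the direction of the row. Nothing is left at the end, since otherwise Lemma \ref{rich} would give $w>w_{r_{k+1}}$ throughout $Q$. This proves \eqref{tube}.

\step2{Choice of a direction}
Call $i$ \emph{good} for $(x,k)$ if the $r_k$-cell of $x$ lies in $G_i$ for some choice of $n$ directions. Then \eqref{tube} holds for the good cells, and at most $n-1$ indices are not good. So for each $x$, some $i$ is good for all $k$ outside a set $\mathcal B$ with $|\mathcal B|\le n\e L$.

There are boundedly many pairs $(i,\mathcal B)$, so we fix one. Let $W_k$ be $w_{r_k}$ restricted to the set where $i$ is good for all $k'\ge k$ outside $\mathcal B$, and put $\widetilde W_k=W_k*\phi_{r_k}$. We have to estimate $\int\widetilde W_0|g_i|^2$. For the tube $T$ centred at the origin, \eqref{tube} gives
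\begin{equation}\label{iter}
\widetilde W_k*\phi_T\lesssim M^\e h^{-C}\,\widetilde W_{k+1}\quad(k\notin\mathcal B),\qquad
\widetilde W_k*\phi_T\lesssim M^n\,\widetilde W_{k+1}\quad(k\in\mathcal B).
\end{equation}
The product of all these factors is $O(\delta^{-C\e})$.

\step3{Iteration}
At stage $k$, split each surviving function smoothly into pieces with spectra in cubes of side $\approx1/r_k$, and apply (b) with the weight $\widetilde W_k$.

If a cube meets only one of the sets $\theta_j$ occurring in $g_i$, stop. The piece is then $f_j$ with a bump multiplier applied. By (c) and \eqref{A1}, the stopped pieces contribute at most $(\log\frac1\delta)^B\sum\int w|f_j|^2$, up to a constant.

If a cube meets two of these sets, note that \eqref{sep} implies $|e_i\cdot(\xi-\xi')|\le|\xi-\xi'|/M$ for points in different sets. Hence the whole spectrum in that cube lies in a slab of width $O(1/r_{k+1})$ orthogonal to $e_i$. By (a) and \eqref{iter} we may pass to the weight $\widetilde W_{k+1}$.

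The $\theta_j$ are $c\delta$-separated, so every piece has stopped by stage $L$.
\end{proof}

\subsection{Macbeath regions}
For a bounded open convex set $\Omega$ and $z\in\Omega$ let $\M_\Omega(z)=(\Omega-z)\cap(z-\Omega)$. Recall that the Hilbert metric of $\Omega$ has infinitesimal unit balls comparable to $\M_\Omega(z)$, and that segments are geodesics. Affine maps from one domain into another do not increase distances.

If $z,z'$ are at bounded distance, then $z'-z\in C\M_\Omega(z)$, the two regions are comparable, and every affine function positive on $\Omega$ has comparable values at $z$ and $z'$. The sets $z+\frac12\M_\Omega(z)$ have bounded diameter. For $1$-separated points the sets $z+c\M_\Omega(z)$ are disjoint. Finally, every $z$ lies in a half-space which cuts from $\Omega$ a volume $O(|\M_\Omega(z)|)$; see [BL].

\begin{lem}\label{mac}
Assume Theorem \ref{TW} in dimension $n$. Let $\Omega\subset B(0,C)$, and let $z_j\in\Omega$ have Euclidean distance $\gtrsim\delta$ from $\partial\Omega$, with $O(1)$ of them in any Hilbert ball of radius $1$. Let the spectrum of $f_j$ lie within bounded Hilbert distance of $z_j$. Then the inequality of Theorem \ref{TW} holds.
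\end{lem}
\begin{proof}
Split each $f_j$ into $O(1)$ parts by multipliers adapted to $\M_\Omega(z_j)$. By \eqref{A1} these cost only logarithms on $L^2(w)$. After re-centring, we may assume that the spectra lie in $z_j+\frac14\M_\Omega(z_j)$. At another logarithmic cost, $|\M_\Omega(z_j)|\approx v$ for all $j$.

For each $j$ there is a supporting hyperplane whose distance function $D$ satisfies $|\Omega\cap\{D\le D(z_j)\}|\lesssim v$. If $D(z_i)>4D(z_j)$, the hyperplane $\{D=2D(z_j)\}$ separates the $i$-th double from the $j$-th. For all other $i$, the set $z_i+\M_\Omega(z_i)$ lies in $\Omega\cap\{D\le8D(z_j)\}$, which has volume $O(v)$. So there are $O(1)$ such $i$. Colouring a graph of bounded out-degree gives $O(1)$ families in convex position.
\end{proof}

\subsection{Proof of Theorem \ref{TW}}
We use induction on $n$. For $n=1$ there are at most two sets. Let $\Omega$ be the open $h$-neighbourhood of the convex hull of the doubles.

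Call $\theta_j$ \emph{thick} if its width in direction $\n_j$ exceeds $h$. By \eqref{sep} the normals of thick sets are $ch$-separated. So there are $O(h^{-d})$ of them, and we treat them by Cauchy--Schwarz. The centre of any other set lies within $2h$ of the supporting hyperplane of $\Omega$ with normal $\n_j$.

Among these centres choose a maximal set $\{z_\omega\}$ which is $1$-separated in the Hilbert metric. Assign each remaining $j$ to a nearest $z_\omega$, and let $f_\omega$ be the sum over the group $\omega$. There are $O(h^{-n})$ groups. We will prove
\begin{equation}\label{onestep}
\int w\Big|\sum_jf_j\Big|^2\lesssim h^{-\e}\sum_\omega\int w|f_\omega|^2+\delta^{-C\e}\sum_j\int w|f_j|^2 .
\end{equation}

This implies the theorem. The doubles of a group lie in $z_\omega+C\M_\Omega(z_\omega)$, which has volume $O(h)$. Put their convex hull into John position in the unit ball and apply \eqref{onestep} again. The accumulated linear map has singular values between $c$ and $C/\delta$, so the assumptions made before Lemma \ref{broad} persist. Each step reduces the volume of the hull by a factor $O(h)$. The process therefore ends after $O(\e^{-3})$ steps, with total loss $\delta^{-C\e}$.

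\step1{Broad and narrow}
Cover the sphere by caps of radius $1/M$. Split each $f_\omega$ into \emph{atoms} according to the cap containing $\n_j$, and call the centre of the cap the direction of the atom. For an $r_0$-cell $Q$, let the size of an atom $g$ be $(|g|^2*\phi_{r_0})(c_Q)$.

Select up to $\ell$ atoms. Each time take the largest one whose direction is farther than $h$ from all subspaces spanned by at most $n-1$ earlier directions. We obtain $O(1)$ hyperplanes with the following property. Either all directions lie within $h$ of them, or $\ell$ atoms were selected and every atom with direction not within $h$ of them is no larger than each selected atom.

Call $\omega$ \emph{narrow} for $Q$ if at least one of its atoms has direction within $h$ of one of these hyperplanes. There are $O(\delta^{-C\e})$ possible selections. Also $\sup_Q|g|^2$ is $O(h^{-n})$ times the size of $g$. By Lemma \ref{broad}, the groups which are not narrow contribute at most the last term of \eqref{onestep}.

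Let $\psi_Q$ be a Schwartz function adapted to $Q$, with spectrum in $B(0,h/2)$ and $|\psi_Q|\ge1$ on $Q$. The spectrum of $F_\omega=\psi_Qf_\omega$ is within bounded Hilbert distance of $z_\omega$. Since $\sum_Q|\psi_Q|^2\lesssim1$, it remains to show
\begin{equation}\label{narrow}
\int w\Big|\sum F_\omega\Big|^2\lesssim h^{-\e}\sum\int w|F_\omega|^2
\end{equation}
for any set of groups which are narrow on account of one hyperplane $e^\perp$.

\step2{First projection}
Let $\pi$ be the projection along $e$. Collect the $\omega$ into families $\Xi$ by a maximal $1$-separated subset of $\{\pi z_\omega\}$ in the Hilbert metric of $\pi\Omega$. Apply Lemma \ref{mac} in dimension $n-1$, with $h$ in place of $\delta$, on each translate of $e^\perp$. This reduces \eqref{narrow} to a single family $\Xi$.

By narrowness there is a unit vector $u\perp e$ such that a point $z_\omega$ of this family is within $O(h)$ of the supporting hyperplane with normal $u$. The distance $D$ to that hyperplane factors through $\pi$. So $D\le C_1h$ on the Hilbert balls containing the spectra of all $F_\omega$, $\omega\in\Xi$.

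\step3{Second projection}
Let $\pi'$ be the projection along $u$, and put $\Omega'=\pi'(\Omega\cap\{D<3C_1h\})$. The truncation does not change $\M_\Omega(z)$ where $D(z)\le C_1h$. So the projected spectrum of $F_\omega$ is within bounded distance of $\pi'z_\omega$ in $\Omega'$.

Let $z=z_\omega$ and $y\in\M_{\Omega'}(\pi'z)$. Then $z\pm y+s_\pm u\in\Omega$ for some $s_\pm=O(h)$. Since $B(z,h)\subset\Omega$, convexity gives $z\pm cy\in\Omega$. It follows that $\M_\Omega(z)$ is comparable to $\M_{\Omega'}(\pi'z)+[-h,h]u$.

The sets $z_\omega+c\M_\Omega(z_\omega)$ are disjoint and lie in a slab of width $O(h)$. Comparing volumes, a unit Hilbert ball of $\Omega'$ contains $O(1)$ of the points $\pi'z_\omega$. Lemma \ref{mac} on the translates of $u^\perp$ now gives \eqref{narrow}. \qed

\section{$L^p$-estimates for exponential sums}\label{ch4}

\begin{defi}
A finite set $A\subset\R^n$ is \emph{$R$-exposed} if it is $10R$-separated and each $\xi\in A$ has a unit vector $\n_\xi$ with $\n_\xi\cdot(\xi-\xi')\ge|\xi-\xi'|/R$ for all $\xi'\in A$. We denote by $\Lambda_p(A)$ the best constant in
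\[
\Big\|\sum_{\xi\in A}a_\xi e^{ix\cdot\xi}\Big\|_{L^p(B(0,1))}\le\Lambda_p(A)\|a\|_{\ell^2}.
\]
\end{defi}

The $\n_\xi$ are $1/R$-separated, so $|A|\lesssim R^d$. The diameter of $A$ is unrestricted. In this chapter $R$ is large, and $\lessapprox$ allows a factor $C_\e R^\e$ for every $\e>0$.

\begin{thm}\label{TD}
Every $R$-exposed set in $\R^n$, $n\ge2$, satisfies $\Lambda_{p_*}(A)\lessapprox1$.
\end{thm}

Call $A$ \emph{$B$-balanced} if all its nonzero distances lie in some interval $[s,R^Bs]$. For such sets the claim follows from Theorem \ref{T2}, applied to balls of radius $s/(10R)$, where $s$ is the least distance.

We also note the following. Let $p\ge2$, let $F_c$ have spectrum in $B(\xi_c,r)$ with $r\ge1$, and let $X$ be a union of unit balls. Then
\begin{equation}\label{LC}
\int_X\Big|\sum_cF_c\Big|^p\lesssim\Lambda_p(\{\xi_c/r\})^p\,\sup_y\int_{X+y}\Big(\sum_c|F_c|^2\Big)^{p/2}.
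\end{equation}
To see this, expand $e^{-ix\cdot\xi_c}F_c(x)$ in a Taylor series on $B(x_0,1/r)$. The derivatives of order $k$ at $x_0$ have $\ell^2$-norm at most $(Cr)^k(\sum|F_c|^2*\phi_{1/r})^{1/2}(x_0)$. Apply the definition of $\Lambda_p$ term by term and integrate over $x_0\in X$.

\begin{lem}\label{tri}
Let $2<p\le\min(4,\frac{2d}{d-1})$ and $0<10a\le\beta\le1$. Suppose that exposed sets in $\R^{n-1}$ satisfy $\Lambda_p\lessapprox1$, and that those in $\R^n$ satisfy $\Lambda_p(A)\lessapprox|A|^\beta$. Then there are $c>0$ and $B$, depending only on $n,p,a$, such that every $R$-exposed set $A\subset\R^n$ with $N$ points is the union of $O(N^{3a})$ sets which are $B$-balanced and one set $A_0$ with $\Lambda_p(A_0)\lessapprox N^{\beta-c}$.
\end{lem}

Theorem \ref{TD} follows by induction on $n$, since exposed sets in $\R$ have at most two points. Indeed, suppose the infimum $\beta_0$ of the valid exponents for $p=p_*$ were positive. Apply the lemma with $a=\beta_0/10$ and $\beta$ close to $\beta_0$. It gives the valid exponent $\max(\beta-c,3a)<\beta_0$, a contradiction.

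\begin{proof}[Proof of Lemma \ref{tri}]
\step1{Sets with a gap}
Suppose $A'\subset A$ consists of $I$ clusters $A_c\subset B(\xi_c,r)$, where $r\ge1$ and the centres $\xi_c\in A$ are $R^3r/4$-separated. Suppose $|A_c|\le L$, with $I,L\lesssim N^{1-a}$ and $IL\lesssim N$. We show that
\begin{equation}\label{gap}
\Lambda_p(A')\lessapprox N^{\beta-c_1}\qquad\text{for some }c_1=c_1(n,p,a)>0.
\end{equation}
After splitting into $O(1)$ parts and rotating, each $\n_\xi$ is a positive multiple of $(u_\xi,1)$ with $|u_\xi|\le1$. Let $\Gamma_c\subset\R^d$ be the $(CR)^{-1}$-neighbourhood of the convex hull of $\{u_\xi:\xi\in A_c\}$. Then
\[
(u,1)\cdot(\xi_c-\xi_{c'})\gtrsim|\xi_c-\xi_{c'}|/R\qquad\text{for }u\in\Gamma_c .
\]
Suppose that a hyperplane $H_y=\{u:(u,1)\cdot y=0\}$ meets $\Gamma_c$ for all $c$ in some collection. Then the projections of the corresponding points $\xi_c/r$ along $y$ form a $CR$-exposed set in $\R^{n-1}$. By Fubini's theorem and \eqref{LC}, the union of these clusters has $\Lambda_p\lessapprox L^\beta$.

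Let $\vartheta=N^{-a^2}$. Remove such collections of at least $\vartheta I$ clusters for as long as possible. The removed part has $\Lambda_p\lessapprox\vartheta^{-1}L^\beta$, which is acceptable.

For each remaining $c$ choose a parallelepiped $\Pi_c\supset\Gamma_c$ inside a bounded dilate of $\Gamma_c$. If a hyperplane meets $\Pi_c$, its distance from $\Gamma_c$ is at most a constant times the width of $\Gamma_c$ in the normal direction. These widths lie between $(CR)^{-1}$ and $C$. So $O(\log R)$ parallel hyperplanes meet all such $\Gamma_c$, and every hyperplane meets only $O(\vartheta I\log R)$ of the $\Pi_c$.

Let $P_c$ be the Fourier projection to $\{y:H_y\cap\Pi_c\ne\emptyset\}$. It is built from boundedly many half-space projections, so it is bounded on $L^s$ for $1<s<\infty$. Interpolate the bound from Plancherel's theorem with the triangle inequality for $s$ near $1$. For any $I'\ge\vartheta^{1/2}I$ remaining indices this gives
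\begin{equation}\label{hl}
\Big\|\sum P_cG_c\Big\|_{p/2}\lessapprox\vartheta^{c_2}I'\max_c\|G_c\|_{p/2},\qquad c_2=c_2(p)>0.
\end{equation}

Now let $f_c$ be an exponential sum on $A_c$ with coefficient vector $a_c$. At a logarithmic cost, the nonzero $\|a_c\|_2$ are comparable; let their number be $I'$. If $I'<\vartheta^{1/2}I$, then \eqref{LC} gives the constant $(I'L)^\beta$, which is acceptable.

Otherwise take a Schwartz function $\psi$ with spectrum in $B(0,1)$, adapted to any given unit ball, and put $G_c=\psi(|f_c|^2-\|a_c\|_2^2)$. If $y$ is within distance $1$ of $\xi-\xi'$, with $\xi\ne\xi'$ in $A_c$, then $\n_\xi\cdot y>0>\n_{\xi'}\cdot y$. Hence $G_c=P_cG_c$. Moreover $\|G_c\|_{p/2}\lessapprox L^{2\beta}\|a_c\|_2^2$. By \eqref{LC} and \eqref{hl} the constant is $\lessapprox I^\beta(1+\vartheta^{c_2/2}L^\beta)$. This proves \eqref{gap}.

\step2{Different scales}
Let $r_-(\xi)$ and $r_+(\xi)$ be the least radii for which the closed ball about $\xi$ contains at least $N^a$ and $N^{1-a}$ points of $A$, respectively. Let $M\approx N^{c_3}$, where $c_3\ll\min(a,c_1)$. Choose $0=t_0\le t_1\le\dots\le t_M<t_{M+1}=\infty$ such that at most $N/M$ of the numbers $r_-(\xi)$ lie strictly between consecutive ones. Put
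\[
A^i=\{\xi:t_i<r_-(\xi),\ r_+(\xi)<t_{i+1}\},
\]
and let $f_i$ be the part on $A^i$ of a sum with $\|a\|_2=1$.

Let $i<i'$ and $t=t_{i+1}$. Then $A^i$ is covered by $N^a$ balls of radius $2t$, while $A^{i'}$ splits into $O(N^a)$ sets which are $10t$-separated. For one such ball and one such set, the sums $\xi+\xi'$ are $1$-separated. Hence $\|f_if_{i'}\|_{L^2(B(0,1))}\lesssim N^a$. Now use $2<p\le4$ and
\[
\Big|\sum f_i\Big|\le\Big(\sum|f_i|^p\Big)^{1/p}+M\max_{i\ne i'}|f_if_{i'}|^{1/2}.
\]
We get $\Lambda_p(\bigcup A^i)\lessapprox(N/M)^\beta+M^2N^{a}$, which is acceptable.

\step3{A common scale}
For every other point, $[r_-(\xi),r_+(\xi)]$ contains one of $t_1,\dots,t_M$. Fix such a value $t$. Let $J\gg1/c_1$ and $B'=3J+1$.

Consider first the points with $R^{-B'}t<r_-$ and $r_+<R^{B'}t$. They are covered by $N^a$ balls of radius $2R^{B'}t$, and they split into $O(N^a)$ sets which are $R^{-B'}t$-separated. This gives $O(N^{2a})$ balanced sets.

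For the remaining points, $[r_-,r_+]$ contains $[s,R^{B'}s]$ with $s=t$ or $s=R^{-B'}t$. Apply Lemma \ref{tao} with radii $sR^{3l}$, and sort the clusters by dyadic size. This yields $\lessapprox N^{1/J}$ sets as in Step 1; the bounds on $I$ and $L$ follow from the definitions of $r_-$ and $r_+$. Summing \eqref{gap} over these sets and over $t$ completes the proof.
\end{proof}

\section{Proof of the central estimates}\label{ch5}

\subsection{Application of Chapters \ref{ch3} and \ref{ch4}}

\begin{lem}\label{sq}
Let $E,U,g,m$ be as in Proposition \ref{PA}. Partition $E$ into sets $E_c$ of diameter at most $R^B$, and put $S=(\sum_c|\E(g\one_{E_c})|^2)^{1/2}$. Then $\int_US^{p_*}\le C_{B,\e}R^\e m$.
\end{lem}
\begin{proof}
Apply Lemma \ref{tao} to the balls covering $U$, with radii $R^{D^l}$ and $D$ large. Remove from $E$ a mass $R^{-10}$ by \eqref{remove}, and dilate. At the cost of $R^\e$, we may then assume that $\operatorname{diam}E_c\le1$ and $U=\bigcup B(x_i,r)$, with $r\le R^{C(B,\e)}$, and that Lemma \ref{sparse} applies to each $E_c$. We prove the dilation invariant bound $\|S\|_{L^{p_*}(U)}\lesssim r^{\e'}\|g\|_{L^{p_*}(\mu)}$ for every $\e'>0$.

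Test $S^2$ against $V=\sum V_i\ge0$, where the $V_i$ have disjoint supports in the balls $B(x_i,r)$ and $\|V\|_n=1$. Consider one ball, say with $x_i=0$. Let $\psi$ be adapted to it, with spectrum in $B(0,1/(2r))$. As after Theorem \ref{TW}, \eqref{rdf} gives a tempered $w\in\W(r^3,C)$ with
\[
\|w\|_n\lesssim\|V_i\|_n,\qquad\int V_iS^2\lesssim\int w|\psi|^2S^2 .
\]

Let $\Omega$ be the $1/r$-neighbourhood of the convex hull of $E_c$. Partition $E_c$ into sets $E_\omega$ by a maximal $1$-separated set $\{z_\omega\}\subset E_c$ in the Hilbert metric of $\Omega$, and put $F_\omega=\E(g\one_{E_\omega})$. With $T=\M_\Omega(z_\omega)^\circ$, Lemma \ref{mac} and (a) give
\[
\int w\Big|\psi\sum_\omega F_\omega\Big|^2\lesssim r^{\e'}\sum_\omega\int(w*\phi_T)|\psi F_\omega|^2 .
\]

If $u\in\n(E_\omega)$, then $cru\in T$. So \eqref{A1} bounds $w*\phi_T(x)$, up to logarithms, by $r^{-1}\int_0^rw(x+tu)\dd t$. Let $|x|\le r^2$ and $r^3\le s\le2r^3$. The first $r$ units of the segment from $x$ to $su$ stay within $O(1)$ of the points $x+tu$. Temperedness and the bound on $\Pm_{r^3}w(su)$, with a single nonzero vector, therefore give
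\[
\int_0^rw(x+tu)\dd t\lesssim(\log r)^Cs\,w(su).
\]
For $|x|>r^2$ use $\|w\|_\infty\lesssim\|w\|_n$. Altogether
\[
w*\phi_T(x)\lesssim r^{\e'-1}\Big(1+\frac{|x|}r\Big)\Theta_i(u),\qquad
\Theta_i(u)=\|w\|_n+\int_{r^3}^{2r^3}w(su)\dd s .
\]
Polar coordinates show $\|\Theta_i\|_{L^n(S^{n-1})}\lesssim\|V_i\|_n$. Thus $\Theta=\max_i\Theta_i$ has norm $O(1)$.

Sum over $i$ by Lemma \ref{sparse}. The tails of $\psi$ are handled by translating all the balls simultaneously. Then sum over $\omega$ and $c$. This gives
\[
\int VS^2\lesssim r^{2\e'}\int\Theta(\n(\xi))\,|g|^2\kappa^{\frac2{n+1}}\dd\sigma
\le r^{2\e'}\Big(\int\Theta(\n(\xi))^n\kappa\dd\sigma\Big)^{1/n}\|g\|_{L^{p_*}(\mu)}^2 .
\]
The last integral equals $\|\Theta\|_n^n$, because the Gauss map is bijective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PA}]
Apply Lemma \ref{tao} to the balls covering $E$, with radii $R^{Bl+1}$ and $B=B(n)$ large. This splits $E$ into $O(R^\e)$ \emph{clustered} sets. Each consists of clusters $E_c$ of diameter at most $r\le R^{C(\e)}$, at mutual distances $\gtrsim R^Br$.

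Clusters of mass less than $R^{-10}$ may be discarded. By \eqref{hold}, the others have $\nu(E_c)\ge R^{-C}$. So there is $\xi_c\in E_c$ whose normal avoids the $R^{-C'}$-neighbourhoods of the hyperplanes orthogonal to the directions towards the other clusters. Since $\n(\xi_c)\cdot(\xi_c-\xi_{c'})\ge0$, the set $A=\{\xi_c/r\}$ is $2R^{C'}$-exposed.

For $g$ supported on one clustered set and $p\ge p_*$, \eqref{LC} and Lemma \ref{sq} give
\begin{equation}\label{clus}
\int_U|\E g|^p\lesssim R^{\e'}\Lambda_p(A)^p\,\|S\|_\infty^{p-p_*}\,m\qquad\text{for every }\e'>0.
\end{equation}
Now take $p=p_*$ and use Theorem \ref{TD}.
\end{proof}

\subsection{Completing the proof}
It remains to prove Proposition \ref{PB}. Let $\Delta$ be small in terms of $\e$. Choose $\eta\ll\eta_2\ll\eta_1\ll\Delta$, each sufficiently small in terms of the larger ones, and put $\lambda=R^\eta$ and $h=R^{-\eta_1}$.

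We repeatedly pass to subsets of $E$ and $U$, losing $R^{C\Delta}$ in total. We also apply linear maps, which preserve $|U|m^{1/\alpha}$ and the conclusion. The letters $E,U,m,g$ always denote the current objects.

One observation is used several times. Let $H$ be the function on $U$ of modulus one with $H\,\E g=|\E g|$. The set where $\operatorname{Re}(g\hat H)\ge|U|/(2\lambda)$ has mass at least $m/(2\lambda)$. Restricting $E$ to it, we obtain the \emph{hereditary property}:
\begin{equation}\label{her}
\text{for every }E'\subset E,\quad|\E(g\one_{E'})|\gtrsim\mu(E')/\lambda\ \text{ on a proportion }\gtrsim1/\lambda\text{ of }U.
\end{equation}

\step1{Reduction to two ranges of scales}
Let $p=2d/(d-1)$ and $\beta=\frac12(1-p_*/p)$. By Theorem \ref{TD} and interpolation with $L^\infty$, Lemma \ref{tri} applies with $a=\Delta$. Let $c$ be its constant.

Arrange \eqref{her}. As in the last proof, pass to a clustered set with $N$ clusters of comparable mass, losing a factor $R^{\e'}$ with $\e'\ll c\Delta$. If $N\le R^\Delta$, keep one cluster.

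Otherwise $A_0$ contains fewer than $N/2$ points. For if not, \eqref{clus} with $\|S\|_\infty\lesssim mN^{-1/2}$ would bound the integral for the clusters of $A_0$ by $R^{\e'}N^{-c}m^{p-1/\alpha}$. This contradicts \eqref{her} and the lower bound on $|U|$. So we may keep $\gtrsim N^{1-3\Delta}$ clusters with balanced centres.

In both cases all distances in $E$ now lie in $[0,R^T]\cup[s,R^Ts]$, for some $s$ and some $T=T(\Delta)$. Replace $U$ by the subset given by \eqref{her}.

\step2{Windows}
Apply Lemma \ref{tao} to $U$, with radii $R^{Bl+1}$, $l\le1/\Delta$, and $B=B(n)$ large. We may then assume that $U$ lies in $J\le R$ balls, called windows, and has comparable measure in each. The windows have a common radius at most $R^{C/\Delta}$, and their distances are $\gtrsim R^B$ times that radius. Arrange \eqref{her} again.

\step3{Normalisation}
Suppose that a proportion $R^{-\eta_2}$ of $E$ has its normals within $h$ of a hyperplane. Restrict to this part, and apply the volume preserving linear map which stretches this band of normals to unit width. The $\nu$-measure of every subset is multiplied by $\approx1/h$.

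After $j$ such steps, \eqref{hold} gives $\nu(E)\ge R^{-C}(cR^{-(n+1)\eta_2}/h)^j$. Since $\nu\lesssim1$, the process stops with $h^{-j}\le R^C$, and the loss of mass is at most $R^\Delta$. So we may assume that no such hyperplane exists.

By \eqref{hold} we may discard the points with $\kappa\notin[R^{-C},R^C]$. At a logarithmic cost, $\kappa$ is then constant on $E$ up to a factor $2$. Thus $\mu$ and $\nu$ are proportional on $E$, up to constants. Write $\nu_0=\nu(E)$.

Use \eqref{remove} to delete the normals within $R^{-C}$ of the directions joining two windows. Finally dilate so that the windows lie in unit balls. If $B$ was large enough, Lemma \ref{sparse} applies to the part of $E$ in any unit cube. The set $E$ meets at most $R^{C/\Delta}$ unit cubes.

\step4{Groups}
Let $\gamma$ be either $\Delta$ or $C_1\Delta$, where $C_1=C_1(n)$ is fixed in Step 6; until then, constants do not depend on $C_1$. Partition the sphere into caps of diameter $R^{-\gamma}$. We may assume $R^\Delta\in\mathbb N$. For $t\in\{0,\Delta,2\Delta,\dots\}$, a \emph{$t$-group} is the part of $E$ in one $R^t$-cell with normals in one cap. By convexity, the part of $E$ with normals in one cap is a Lipschitz graph with constant $O(R^{-\gamma})$.

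By Step 1, after discarding a fixed proportion of $E$, only a bounded number (depending on $\Delta$) of these partitions are distinct. Apply Lemma \ref{unif} to all of them, for both values of $\gamma$. Then each of the $N_t$ nonempty $t$-groups has mass $m/N_t$, up to logarithms. From now on $\lessapprox$ allows a factor $(\lambda/h)^C$ and powers of $\log R$.

Apply \eqref{her}, Lemma \ref{sparse} and \eqref{hold} to a $0$-group. This gives
\[
J(m/N_0)^2\lessapprox(m/N_0)^{d/n}(\nu_0/N_0)^{1/n}.
\]
Now replace $U$ by the subset where $|\E g|\gtrsim m/\lambda$. Since $|U|\ge R^{-C\Delta}m^{-1/\alpha}$, we obtain
\begin{equation}\label{lower}
|U|/J\ge R^{-C\Delta}(J/\nu_0)^{1/d}N_0^{-n/d}.
\end{equation}
Define
\[
\varphi(t)=\log_R(N_0/N_t),\qquad e(t)=t-\varphi(t)/d .
\]
Up to negligible errors, $\varphi$ has slope between $0$ and $d$. Also $\varphi(\infty)\le C/\Delta$ and $N_\infty\lesssim R^{d\gamma}$. The function $e$ measures how far the groups are from filling a hypersurface.

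\step5{The density of $U$}
For $t<t'$, let $D(t,t')$ be the largest proportion of $R^{-t'}$-cells meeting $U$ inside an $R^{-t}$-cell. Put $b=N_t/N_{t'}$. We claim that
\begin{equation}\label{LW}
D(t,t')\lessapprox b^{-n/d}\qquad\text{if }t'-t\le\gamma .
\end{equation}
Further, let $t\le t_1\le t'$ be arbitrary. Suppose that, outside a proportion $R^{-\Delta}$ of the mass, the normals of each $t'$-group have diameter at most $R^{-\tau}$. We claim that
\begin{equation}\label{Mar}
\begin{gathered}
D(t,t')\lessapprox\nu_0^{-1}R^{-G}b^{-n/d},\\
G=\min\Big\{e(t_1)-e(t),\ \frac{\varphi(t')-\varphi(t_1)}2,\ \tau-\frac{\varphi(t')-\varphi(t)}d\Big\}.
\end{gathered}
\end{equation}

For a $t'$-group $F$ put $\rho_F=|\E(g\one_F)|^2/\mu(F)^2\le1$. Let $\rho$ be the mean of $\rho_F$, with $F$ chosen according to mass. Then $\rho\gtrsim\lambda^{-2}$ on $U$. By Bernstein's inequality this persists on the $c\lambda^{-2}R^{-t'}$-neighbourhood of $U$. So it suffices to bound the average of $\rho^n$ or $\rho^2$ over an $R^{-t}$-cell.

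Let $y$ be the difference of two independent $\mu$-random points of $F$, and let $r=R^t$. Majorise the cell by a function $\psi\ge0$ with spectrum in $B(0,r)$. The average of $\rho_F$ is then $\lesssim\mathbb P(|y|\le r)\lessapprox1/b$.

\emph{Proof of \eqref{LW}.} Expand $\rho^n$. By Step 3, the $n$-tuples whose cap centres have determinant less than $ch^n$ have total weight much smaller than $\lambda^{-2n}$, so we omit them. The spectrum of $\psi\rho_F$ lies in a slab of width $O(r)$ orthogonal to the centre of the cap. Hence the supremum of $\psi\rho_F$ on a line in that direction is $O(r)$ times its integral there. For the other tuples, the Loomis--Whitney inequality now shows that $\prod\rho_{F_i}\le\prod\rho_{F_i}^{1/d}$ has average $\lessapprox b^{-n/d}$.

\emph{Proof of \eqref{Mar}.} Omit the exceptional groups from $\rho$. The average of $\rho^2$ is $\lesssim\mathbb P(|y+\xi-\xi'|\le r)$, where $\xi,\xi'$ are random points of a second, independent group. Given $y$ and $\xi$, this event has probability $\lessapprox1/b$, and it is impossible unless $|\n(\xi)\cdot y|\lesssim r+R^{-\tau}|y|$. The law of $\n(\xi)$ has density $O(1/\nu_0)$. Therefore
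\[
D(t,t')\lessapprox b^{-1}\nu_0^{-1}\big(R^{-\tau}+\mathbb E\min(1,r/|y|)\big).
\]
Put $r_1=R^{t_1}$, $b_1=N_t/N_{t_1}$ and $b_2=b/b_1$. Counting groups on a Lipschitz graph gives
\[
\mathbb P(|y|\le s)\lessapprox(s/r)^d/b\quad(s\ge r),\qquad
\mathbb P(|y|\le s)\lessapprox(s/r_1)^d/b_2\quad(s\ge r_1).
\]
Hence the expectation is $\lessapprox b_1^{-1/d}b_2^{-1}+(r/r_1)b_2^{-1/d}$. Since $d\ge2$, this proves \eqref{Mar}.

\step6{Conclusion}
Choose disjoint ranges $[t,t']$ on which to use \eqref{Mar}. Cut the rest of the axis into intervals of length at most $\gamma$. Use \eqref{LW} on those where $\varphi$ changes, and $D\le1$ on the others. The number of nontrivial factors is bounded in terms of $\Delta$, so their hidden losses multiply to at most $R^\Delta$. The product bounds $|U|/J$. Comparing with \eqref{lower} gives
\begin{equation}\label{budget}
(J/\nu_0)^{1/d}\prod_{\text{chosen ranges}}\nu_0R^{G}\le R^{C\gamma}.
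\end{equation}
Taking $\gamma=\Delta$ and no ranges shows that $J\le R^{C\Delta}$ and $\nu_0\ge R^{-C\Delta}$. From now on $\gamma=C_1\Delta$.

Divide the axis into consecutive \emph{steps}, on each of which (except the last) $\varphi$ increases by $\gamma/2+O(\Delta)$. Call a step \emph{slow} if $e$ increases on it by at least $\gamma/(8d^2)$. A slow step and its complete successor form a range with $G\gtrsim\gamma$, taking $\tau=\gamma$. Fix $C_1$ so large that $\nu_0R^G\ge R^{G/2}$ for such ranges. Then \eqref{budget} shows that there are only $O(1)$ slow steps. On all other complete steps, $\varphi$ has mean slope at least $d-\frac12$.

Next we show that a run $[t,t']$ of such steps makes the groups flat. For a fixed cap, let $\Phi$ be the supremum of the affine functions whose graphs are the tangent planes with normal in that cap. It is convex and Lipschitz. The oscillation of $\nabla\Phi$ on a ball of radius $r$ is at most $Cr^{1-d}$ times the mass of the Laplacian of $\Phi$ on the doubled ball. So the diameters of the normal sets of the $t$-groups inside one $t'$-group add up to $O(R^{(d-1)(t'-t)})$.

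There are at least $R^{(d-1/2)(t'-t)}$ of these $t$-groups, up to logarithms. Their mean diameter is therefore $\lessapprox R^{-(t'-t)/2}$.

Put $x(t)=\varphi(\infty)-\varphi(t)$. If $x(t')\ge C_2\gamma$ with $C_2$ large, there is such a run of length $\gtrsim x(t')$ above $t'$, because only $O(1)$ steps are slow. By Markov's inequality, \eqref{Mar} is then available at $t'$ with $\tau=cx(t')$.

Choose levels $t^1>t^2>\dots$, ending at $0$, with $x(t^i)=(1+c/4)^iC_2\gamma+O(\Delta)$ before the last one. Apply \eqref{budget} to the single range $[t^{i+2},t^i]$, with $t_1=t^{i+1}$. It gives $G\le C\gamma$. If $C_2$ is large, the last two entries in the minimum defining $G$ exceed $C\gamma$. Hence
\[
e(t^{i+1})-e(t^{i+2})\le C\gamma .
\]
There are $O(\log\frac1\Delta)$ levels. So $t=t^2$ satisfies
\[
e(t)\lesssim\Delta\log\tfrac1\Delta,\qquad x(t)\lesssim\Delta .
\]
If there are fewer than three levels, $t=0$ has the same properties.

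Let $P$ be an $R^t$-cell containing a $t$-group. It carries mass at least $R^{-C\Delta}m$, and $|P|=R^{nt}\le R^{ne(t)}N_0^{n/d}$. Moreover \eqref{LW} and $J\le R^{C\Delta}$ give $|U|\le R^{C\Delta}N_0^{-n/d}$. Therefore $|P|\le R^{C\Delta\log(1/\Delta)}/|U|$. Undo the linear maps and take $\Delta$ small. This proves Proposition \ref{PB}, and with it Theorem \ref{T1}. \qed

\section{Appendix}

We begin with two standard pigeonholing lemmas. The first is a variant of Tao's [T].

\begin{lem}\label{tao}
Let $r_0,\dots,r_J>0$ with $r_{l+1}\ge10r_l$. A set of $N\ge2$ points splits into $O(JN^{1/J}\log N)$ subsets, each of which is covered, for some $l<J$, by balls of radius $2r_l$ whose centres belong to the set and are $r_{l+1}/2$-separated.
\end{lem}
\begin{proof}
Let $n_l(\xi)$ count the points within $r_l$ of $\xi$. For some $l$ we have $n_{l+1}(\xi)\le N^{1/J}n_l(\xi)$. Sort the points by $l$ and by the dyadic size of $n_l$. In each class choose a maximal set of centres at mutual distances greater than $2r_l$. Each centre has $O(N^{1/J})$ others within distance $r_{l+1}/2$, so a greedy colouring finishes the proof.
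\end{proof}

\begin{lem}\label{unif}
Given $k$ partitions of a finite measure space, each with at most $N$ cells, there is a subset of proportion $\gtrsim_k(\log N)^{-k}$ on which the nonempty cells of each partition have equal measure up to a factor $O_k((\log N)^k)$.
\end{lem}
\begin{proof}
Discard the cells of proportion less than $1/(2kN)$. Then fix the dyadic measures of the $k$ cells containing a point. This leaves a proportion $\vartheta\gtrsim(\log N)^{-k}$. Now repeatedly delete any cell of which less than a proportion $\vartheta/(2k)$ remains. In total at most $\vartheta/2$ is deleted.
\end{proof}

For the last lemma we recall some results of Alesker [A1, A2]. A smooth function on a domain in $\Hq^n$ is \emph{plurisubharmonic} (psh) if it is subharmonic on all right quaternionic lines. Equivalently, its quaternionic Hessian is nonnegative. Such functions are subharmonic. Let $\det(u_1,\dots,u_n)$ be the mixed Moore determinant of the Hessians, and $\operatorname{MA}(u)=\det(u,\dots,u)$.
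\begin{itemize}
\item[(i)] The mixed determinant is symmetric and multilinear. On nonnegative Hessians it is nonnegative and monotone.
\item[(ii)] The integral $\int u_0\det(u_1,\dots,u_n)$ is symmetric in all $n+1$ functions if one of them has compact support.
\item[(iii)] On a closed Euclidean ball, for smooth $f>0$, there is a smooth psh function $u\le0$ with $\operatorname{MA}(u)=f$ and zero boundary values.
\end{itemize}

\begin{lem}\label{max}
For $n\ge2$ and tempered $V$ we have $\|\Pm_RV\|_n\lesssim(\log R)^C\|V\|_n$.
\end{lem}
\begin{proof}
The denominator in $\Pm_R$ allows a dyadic summation, so we may restrict the supremum to $N,|v_j|\le R$. By translation it then suffices to bound the $L^n$-norm on $B(0,R)$ by that of $V$ on $B(0,CR)$.

Write points of $\Hq^n$ as $x+\mathrm ix'+\mathrm j\zeta$ with $x,x'\in\R^n$ and $\zeta\in\mathbb C^n$. Let $u$ be the solution in (iii) on the ball of radius $CR$, with
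\[
V(x)^n\one_{|\zeta|\le1}\le f\lesssim V(x)^n\big(\one_{|\zeta|\le2}+R^{-2n}\big).
\]
Comparison with a quadratic polynomial on balls of radius $\frac14$ gives
\begin{equation}\label{comp}
-u\gtrsim V(x)\qquad\text{for }|\zeta|\le\tfrac12,\text{ at distance at least $1$ from the boundary.}
\end{equation}

\step1{An $L^n$-bound for $u$}
We follow B\l ocki's argument [Bl]. The function $\rho=\log(1+|\zeta|^2)-C\log R$ is nonpositive and psh, and $\operatorname{MA}(\rho)\gtrsim1$ for $|\zeta|\le1$. Indeed, its Laplacian on the line with direction $a_1+\mathrm ja_2$ is a multiple of the sum of its Levi forms in $\zeta$ at $a_2$ and $\bar a_1$.

By (i) and (ii), for psh $u_2,\dots,u_n$ the operator $\mathcal L=\det(\,\cdot\,,u_2,\dots,u_n)$ has divergence form with nonnegative coefficient matrix. So $\mathcal L(-u)^k\ge-k(-u)^{k-1}\mathcal Lu$. In Green's formula the boundary term has a favourable sign, and we get
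\[
\int(-u)^k\mathcal L\rho\le\int\rho\,\mathcal L(-u)^k\le k\|\rho\|_\infty\int(-u)^{k-1}\mathcal Lu .
\]
Applying this for $k=n,\dots,1$ yields
\begin{equation}\label{blocki}
\int_{|\zeta|\le1}(-u)^n\lesssim(\log R)^n\int f\lesssim(\log R)^nR^n\int_{B(0,CR)}V^n .
\end{equation}
It remains to show that $\Pm_RV(x)\lesssim(\log R)^C|u(q)|$ whenever $q=x+\mathrm ix'+\mathrm j\zeta$ with $|x|,|x'|\le R$ and $|\zeta|\le\frac14$. Integrating the $n$-th power over such $q$ and using \eqref{blocki} then proves the lemma.

\step2{A potential for a product set}
By averaging over subcollections of intervals we may assume that all $|A_j|$ equal one number $a$. The function $v(t)=u(q+\sum v_jt_j)$ is nonpositive and psh on a large fixed ball in $\Hq^n$. Let
\[
Z_j=\{s+\mathrm is'+\mathrm j\zeta'\in\Hq:\ s\in A_j,\ |s'|\le1,\ |\zeta'|\le c/R\}.
\]
By \eqref{comp}, it suffices to show that the mean of $-v$ on $\prod Z_j$ is $\lesssim(\log R)^Ca^{-1}|v(0)|$.

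Let $\lambda_j$ be a smooth majorant of $\one_{Z_j}/|Z_j|$ of comparable height, supported within $c/R$ of $Z_j$. Let $h_j$ be its Newtonian potential in $\R^4$. Integrating the kernel $|t|^{-2}$ shows that
\[
h_j\lesssim a^{-1}\log R\ \text{ everywhere},\qquad h_j\gtrsim a^{-1}\ \text{ on }Z_j,\qquad h_j(t)\lesssim1\ \text{ for }|t|\ge3.
\]
The function $(\sum1/h_j)^{-1}$ is concave and increasing in $(h_1,\dots,h_n)$. Hence
\[
Y(t)=-\Big(\sum_j1/h_j(t_j)\Big)^{-1}
\]
is psh, and its Hessian dominates the diagonal matrix with entries $c(Y/h_j)^2\lambda_j$. Therefore $\operatorname{MA}(Y)\gtrsim(\log R)^{-2n}\prod\lambda_j$ on $\prod Z_j$.

We also have $|Y|\lesssim1$ for $|t|\ge3\sqrt n$. In that region replace $Y$ by a regularised maximum of $Y$ and $\Psi=C(|t|^2-9n-1)$. The new function, still called $Y$, is smooth and psh. It equals $\Psi$ outside a fixed ball $\mathbb B$, and $|Y-\Psi|\lesssim a^{-1}\log R$.

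\step3{Integration by parts}
Let $\mathcal L_k=\det(\,\cdot\,,Y,\dots,Y,\Psi,\dots,\Psi)$, with $k$ copies of $Y$. Then $\operatorname{MA}(Y)-\operatorname{MA}(\Psi)=\sum_{k<n}\mathcal L_k(Y-\Psi)$. So (ii) and $\mathcal L_kv\ge0$ give
\[
\int_{\mathbb B}(-v)\operatorname{MA}(Y)\le C\int_{\mathbb B}(-v)+\|Y-\Psi\|_\infty\sum_{k<n}\int\chi\,\mathcal L_kv .
\]
Here $\chi\ge0$ is a fixed cutoff equal to $1$ near $\mathbb B$. By (ii) again, $\int\chi\mathcal L_kv=\int v\mathcal L_k\chi$. Since $Y=\Psi$ wherever $\chi$ is not locally constant, this is $O(\int_{\operatorname{supp}\chi}|v|)$. As $v$ is nonpositive and subharmonic, the last integral is $O(|v(0)|)$. Together with the lower bound on $\operatorname{MA}(Y)$, this gives the required bound for the mean of $-v$.
\end{proof}

\begin{thebibliography}{CDW}
\bibitem[A1]{A1} S. Alesker, Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables, Bull. Sci. Math. 127 (2003).
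\bibitem[A2]{A2} S. Alesker, Quaternionic Monge--Amp\`ere equations, J. Geom. Anal. 13 (2003).
\bibitem[BL]{BL} I. B\'ar\'any and D. G. Larman, Convex bodies, economic cap coverings, random polytopes, Mathematika 35 (1988).
\bibitem[Bl]{Bl} Z. B\l ocki, Estimates for the complex Monge--Amp\`ere operator, Bull. Polish Acad. Sci. Math. 41 (1993).
\bibitem[BG]{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).
\bibitem[Bu]{Bu} S. Buschenhenke, A sharp $L^p$-$L^q$ Fourier restriction theorem for a conical surface of finite type, arXiv:1208.5876.
\bibitem[CKZ]{CKZ} A. Carbery, C. Kenig and S. Ziesler, Restriction for flat surfaces of revolution in $\R^3$, Proc. Amer. Math. Soc. 135 (2007).
\bibitem[CZ]{CZ} A. Carbery and S. Ziesler, Restriction and decay for flat hypersurfaces, Publ. Mat. 46 (2002).
\bibitem[Ch]{Ch} P.-h. Chung, The sharp Fourier extension estimate for the sphere, arXiv:2611.11060.
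\bibitem[CDW]{CDW} A. Cushman, C. Demeter and S. Wu, Near optimal three-fold additive energy bound for points on convex curves, arXiv:2608.12316.
\bibitem[F]{F} M. Fraccaroli, Uniform Fourier restriction for convex curves, arXiv:2111.06874.
\bibitem[G1]{G1} L. Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015).
\bibitem[G2]{G2} L. Guth, Restriction estimates using polynomial partitioning II, Acta Math. 221 (2018).
\bibitem[GSW]{GSW} L. Guth, N. Solomon and H. Wang, Incidence estimates for well spaced tubes, Geom. Funct. Anal. 29 (2019).
\bibitem[H]{H} J. Hickman, An affine Fourier restriction theorem for conical surfaces, arXiv:1307.3735.
\bibitem[L]{L} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$, arXiv:2210.15015.
\bibitem[N]{N} F. Nicola, Slicing surfaces and Fourier restriction conjecture, arXiv:0804.3696.
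\bibitem[O]{O} D. M. Oberlin, A uniform Fourier restriction theorem for surfaces in $\R^d$, arXiv:1010.0531.
\bibitem[OA1]{OA1} OpenAI, Elliptic capacity propagation and Fourier restriction to the sphere, preprint, September 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, manuscript on Euclidean local smoothing, October 2026; cited here through [Ch] and [Te].
\bibitem[Sj]{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$, Studia Math. 51 (1974).
\bibitem[T]{T} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, Duke Math. J. 96 (1999).
\bibitem[Te]{Te} F. Temur, The square function estimates for cones in arbitrary dimensions and elliptic quadrics, arXiv:2611.07085.
\end{thebibliography}

\end{document}
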